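# The restricted three-body problem below the first critical energy is a Finsler geodesic flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cieliebak, Frauenfelder and van Koert asked in 2011 whether the Moser-regularized restricted three-body problem is fiberwise convex below the first critical energy, so that its orbits are Finsler geodesics. We settle this in the planar and spatial problems. In Moser's coordinates, fiberwise convexity holds at all subcritical energies if and only if the primary carries at most half of the total mass. After composing Moser's regularization with an explicit symplectic shear, it holds around both primaries, for every mass ratio and every subcritical energy. The proofs use no computer assistance.

## 1. Introduction

### The problem

Let $n\in\{2,3\}$. Place a primary of mass $m\in(0,1)$ at the origin of $\mathbb R^n$ and a primary of mass $M=1-m$ at $e=e_1$. Let $Je_1=e_2$, $Je_2=-e_1$ and, if $n=3$, $Je_3=0$. After translating the momenta and adding a constant, the Hamiltonian of the circular restricted three-body problem is

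$$H(q,p)=\frac{|p|^2}{2}-p\cdot Jq-\frac m{|q|}-U(q),\qquad U(q)=M\Big(\frac1{|q-e|}-1-q\cdot e\Big).$$

Let $\ell e$, with $0<\ell<1$, be the position of the first Lagrange point. Its energy $-C_*$ is the first critical value. For $C>C_*$, the bounded component of the energy level around the primary of mass $m$ is

$$\Sigma_C=\{(q,p): H(q,p)=-C,\ 0<|q|<\ell\}.$$

Since $m$ is arbitrary, this covers both primaries.

Moser's regularization [11] regards $p$ as a point of $S^n=\mathbb R^n\cup\{\infty\}$ and $-q$ as a covector at $p$. The Liouville form is then $\Lambda=-q\cdot dp$. Let $\overline\Sigma_C$ be the closure of $\Sigma_C$ in $T^*S^n$.

A smooth hypersurface in $T^*S^n$ is *fiberwise convex* if it meets each fiber transversally in a sphere that encloses the origin and has positive definite second fundamental form. Such a hypersurface is the unit cotangent bundle of a smooth, possibly nonreversible, Finsler metric. The Reeb flow of $\Lambda$ on it is the geodesic flow of that metric.

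Cieliebak, Frauenfelder and van Koert [3, §1] asked whether $\overline\Sigma_C$ is fiberwise convex. Their aim was to interpret the orbits as Finsler geodesics and their Conley–Zehnder indices as Morse indices. The question is also recorded as open in [4, 6, 7].

### Previous results

- The hypersurface $\overline\Sigma_C$ is fiberwise star-shaped. This is due to Albers, Frauenfelder, van Koert and Paternain [1] for $n=2$, and to Cho, Jung and Kim [2] for $n=3$.
- Fiberwise convexity at all subcritical energies is known for two planar limit problems: the rotating Kepler problem [3] and Hill's lunar problem (Lee [7]).
- In the planar Euler problem of two fixed centers, Kim [6] proved fiberwise convexity for equal masses. He also showed that it fails around the heavier body near the critical energy.

Liu and Salomão studied the different notions of convexity in $\mathbb R^4$ and dynamical convexity. They treated the planar problem for nearly equal masses [8], Hill's problem [9], and sufficiently small mass ratios [10].

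To my knowledge, a Finsler description at all subcritical energies was not known for any pair of positive masses, in either dimension.

### New results

For $\lambda\ge0$ define the *radial shear*

$$\Psi_\lambda(q,p)=\Big(q,\ p-\lambda\frac q{|q|}\Big).$$

We show in §3 that it extends to a diffeomorphism of the complement of the zero section in $T^*S^n$, and that it preserves $\Lambda$.

**Theorem A.** *Let $n\in\{2,3\}$, $0<m<1$ and $C>C_*$. For all sufficiently large $\lambda$, the hypersurface $\Psi_\lambda(\overline\Sigma_C)$ is fiberwise convex. Thus $\Psi_\lambda$ conjugates the Reeb flow of $(\overline\Sigma_C,\Lambda)$, including collision orbits, to the geodesic flow of a Finsler metric on $S^n$. Actions of periodic orbits equal lengths of closed geodesics.*

The second theorem answers the question in its original coordinates.

**Theorem B.** *Let $n\in\{2,3\}$.*

1. *If $0<m\le\frac12$, then $\overline\Sigma_C$ is fiberwise convex for every $C>C_*$.*
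2. *If $\frac12<m<1$, there is $\varepsilon>0$ such that, for every $C\in(C_*,C_*+\varepsilon)$, some fiber of $\overline\Sigma_C$ bounds a nonconvex domain.*

So for every pair of unequal masses, Moser's regularization alone fails around the heavier primary near the critical energy.

### Method

We follow the idea of Frauenfelder, van Koert and Zhao [5]. The Levi-Civita embedding of the rotating Kepler problem is not always convex. They restore convexity by composing it with a second symplectic map, the Ligon–Schaaf map, which comes from the hidden symmetry of the Kepler problem. In the new coordinates the curvature can be estimated explicitly.

We apply this idea to Moser's regularization. Our second map is the flow $\Psi_\lambda$ of the function $|q|$, one of the generators of the Kepler problem's dynamical algebra $\mathfrak{so}(n+1,2)$. As $\lambda\to\infty$, the curvature condition involves only derivatives of the potential along rays from the primary. The worst ray points towards the other primary, and on it the potential factors. A different, polynomial shear is used in [9] for convexity in $\mathbb R^4$.

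Throughout, $r=|q|$ and $u=q/r$. We write $f_\xi$ and $f_{\xi\xi}$ for derivatives in $q$ along a constant vector $\xi$.

## 2. The potential along rays

Write

$$H=\tfrac12|v|^2-\Omega(q),\qquad v=p-Jq,\qquad \Omega=\frac mr+\frac{|Jq|^2}2+U.$$

We also use $\widehat\Omega=m/r+r^2/2+U$, which satisfies $\widehat\Omega\ge\Omega$. On the segment between the primaries, both functions equal

$$W(r)=\frac mr+\frac{r^2}2+\frac{Mr^2}{1-r},\qquad 0<r<1.$$

We have

$$W''=1+\frac{2m}{r^3}+\frac{2M}{(1-r)^3}\ge3 .$$

The unique minimum point of $W$ is $\ell$, and $C_*=W(\ell)>0$. In particular $W'<0$ on $(0,\ell)$. Put

$$L=1-\ell,\qquad \nu(r)=\sqrt{2(W(r)-C_*)}\quad(0<r<\ell).$$

**Lemma 1.** *For every unit vector $u$ and $0<r\le\ell$, at $q=ru$ we have*

$$\Omega\le\widehat\Omega\le W,\qquad \partial_r\Omega\le W',\qquad \partial_r^2(r\Omega)\le(rW)''.$$

*Proof.* The Legendre expansion gives $U(ru)=M\sum_{k\ge2}P_k(u\cdot e)r^k$. Since $P_k\le P_k(1)=1$ on $[-1,1]$ and $|Ju|\le1$, both $W-\widehat\Omega$ and $W-\Omega$ are power series in $r$ with nonnegative coefficients. ∎

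Since $|v|^2=2(\Omega-C)$ on $\Sigma_C$, it follows that

$$|v|<\nu(r)\quad\text{on }\Sigma_C. \tag{1}$$

**Lemma 2.** *The following hold on $(0,\ell)$.*

(a) *If $W''\ge k>0$ on $(0,\ell)$, then $|W'|\ge\sqrt k\,\nu$. In particular $|W'|\ge\sqrt3\,\nu$.*

(b) *$(r\nu)''<-2$. Equivalently,*

$$\frac{rW'^2}{\nu^2}-(rW)''-2\nu>0. \tag{2}$$

*Proof.* (a) The function $W'^2-k\nu^2$ vanishes at $\ell$ and has derivative $2W'(W''-k)\le0$.

(b) Subtracting from $W$ its first-order Taylor polynomial at $\ell$ gives

$$\nu^2=(\ell-r)^2\Big(1+\frac ar+\frac b{1-r}\Big),\qquad a=\frac{2m}{\ell^2},\quad b=\frac{2M}{L^2}.$$

Thus $r\nu=(\ell-r)g$, where $g=\sqrt{ar+r^2G}$ and $G=1+b/(1-r)$. Since $G$ is increasing and $G\ge1$,

$$2gg'\ge a+2rG=\sqrt{a^2+4Gg^2}>2g .$$

Hence $g'>1$.

Next, the function $h=(1-r)g$ equals $\sqrt{f_1f_2}$, where

$$f_1=r(1-r),\qquad f_2=r(1-r)+a(1-r)+br.$$

Both factors are positive and have second derivative $-2$. Therefore

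$$h''=-\frac{f_1+f_2}{h}-\frac{(f_1'f_2-f_1f_2')^2}{4h^3}\le-2.$$

With $\theta=(\ell-r)/(1-r)\in(0,1)$ we obtain

$$(r\nu)''=(\ell-r)g''-2g'=\theta h''-2(1-\theta)g'<-2.$$

Finally, $\nu\nu'=W'$ gives $\nu\,(r\nu)''=(rW)''-rW'^2/\nu^2$, which yields (2). ∎

## 3. The sheared regularization

Near $\infty\in S^n$ use the cotangent chart $(X,Y)$ defined by

$$p=\frac X{|X|^2},\qquad q=|X|^2Y-2(X\cdot Y)X.$$

Then $q\cdot dp=Y\cdot dX$, and

$$|q|=|X|^2|Y|,\quad |q||p|^2=|Y|,\quad p\cdot q=-X\cdot Y,\quad p\cdot Jq=X\cdot JY. \tag{3}$$

So $|q|$ extends smoothly to the complement of the zero section in $T^*S^n$, and it is fiberwise homogeneous of degree one. Its Hamiltonian flow is therefore complete and preserves $\Lambda$. Over $\mathbb R^n$ this flow is $\Psi_\lambda$, which gives the extension announced in §1.

For $P\in\mathbb R^n$, the fiber of $\Psi_\lambda(\Sigma_C)$ over $P$ is the zero set in $\{0<r<\ell\}$ of

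$$K(q)=r\big(H(q,P+\lambda u)+C\big)=r\varphi(q)+\lambda P\cdot q-m, \tag{4}$$

where

$$\varphi(q)=\tfrac12(|P|^2+\lambda^2)+C-P\cdot Jq-U(q).$$

For $\lambda=0$, the next lemma is the star-shapedness theorem of [1, 2].

**Lemma 3.** *Let $C>C_*$ and $\lambda\ge0$. Then $\Psi_\lambda(\overline\Sigma_C)$ is a smooth compact hypersurface, and each ray in each cotangent fiber meets it exactly once, transversally. On the finite fibers $\partial_rK>0$. The fiber over $\infty$ is the round sphere $|Y|=2m$.*

*Proof.* Along a ray $q=ru$ over $P$, the vector $p=P+\lambda u$ is constant. We have $H(ru,p)\to-\infty$ as $r\to0$, and $H(\ell u,p)\ge-C_*>-C$ by Lemma 1. At any solution of $H=-C$ with $r<\ell$, Lemmas 1 and 2(a) and inequality (1) give

$$\partial_rH=-v\cdot Ju-\partial_r\Omega\ge|W'|-\nu>0.$$

So there is exactly one solution, and it depends smoothly on $(P,u,C)$.

Applying (3) with $P$ in place of $p$ gives

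$$K=\tfrac12|Y|-m-\lambda X\cdot Y+|X|^2|Y|\big(\tfrac12\lambda^2+C-X\cdot JY-U(q)\big).$$

This is smooth near $\{X=0,\ |Y|=2m\}$. By the implicit function theorem, its zero set there is a smooth family of radial graphs. For small $X\ne0$ these lie in $\{0<r<\ell\}$, so they are the fibers just found. ∎

Since $\Lambda(X_H)=r\,\partial_rH>0$, the Reeb flow on $\Sigma_C$ is a positive reparametrization of the Hamiltonian flow.

## 4. Proof of Theorem A

By Lemma 3, it suffices to prove for large $\lambda$ that

$$\xi\ne0,\quad K_\xi=0\quad\Longrightarrow\quad K_{\xi\xi}>0 \tag{5}$$

at every point of every finite fiber. We label these points by the original points $(q,p)\in\Sigma_C$, so that $P=p-\lambda u$. Derivatives are taken with $P$ fixed.

Write $\xi=su+\eta$ with $\eta\perp u$. Then $r_\xi=s$ and $r_{\xi\xi}=|\eta|^2/r$. From (4), at a point where $K=0$,

$$\varphi=\frac mr-\lambda\,p\cdot u+\lambda^2,\qquad \varphi_\xi=-p\cdot J\xi-\lambda\,Ju\cdot\eta-U_\xi, \tag{6}$$

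$$K_\xi=\frac{ms}r+\lambda\,p\cdot\eta+r\varphi_\xi,\qquad K_{\xi\xi}=\frac{\varphi|\eta|^2}r+2s\varphi_\xi-rU_{\xi\xi}. \tag{7}$$

### Near collision

**Lemma 4.** *There is $r_0>0$, depending only on $m$, such that (5) holds whenever $r\le r_0$, for all $\lambda\ge0$ and all $C>C_*$.*

*Proof.* Below, $c$ denotes constants depending only on $m$. The first two derivatives of $U$ are bounded on $\{r\le\ell\}$.

By (1), $|p|\le\sqrt{2W}+r$. Hence $|p|^2\le3m/r$ for small $r$, and (6) gives

$$\varphi\ge\Big(1-\frac{\sqrt3}2\Big)\Big(\lambda^2+\frac mr\Big)\ge\frac18\Big(\lambda^2+\frac mr\Big).$$

Put $N=(\lambda^2+m/r)^{1/2}|\eta|$. Then $\lambda|\eta|\le N$ and $|\eta|\le c\sqrt r\,N$, so

$$|\varphi_\xi|\le c\,(r^{-1/2}|s|+N).$$

If $K_\xi=0$, then (7) gives $m|s|\le c\sqrt r\,N+cr^{3/2}|s|$. For small $r$ this implies $|s|\le c\sqrt r\,N$. Consequently $|\xi|\le c\sqrt r\,N$ and $|\varphi_\xi|\le cN$. In particular $N>0$ when $\xi\ne0$. By (7),

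$$K_{\xi\xi}\ge N^2\Big(\frac1{8r}-c\sqrt r-cr^2\Big),$$

which is positive for small $r$. ∎

### Away from collision

The set $Z=\Sigma_C\cap\{r\ge r_0\}$ is compact and independent of $\lambda$. Rescale the tangential part of $\xi$ by writing

$$\xi=su+\zeta/\lambda,\qquad \zeta\perp u.$$

Then $K_\xi$ is a linear form $E_\lambda(s,\zeta)$, and $K_{\xi\xi}$ is a quadratic form $Q_\lambda(s,\zeta)$. By (6) and (7), their coefficients converge uniformly on $Z$ as $\lambda\to\infty$. Indeed, $\varphi/\lambda^2\to1$ and

$$\varphi_\xi\longrightarrow-s\,p\cdot Ju-Ju\cdot\zeta-s\,\partial_rU .$$

Substitute $p=v+rJu$, and use

$$\partial_r\Omega=-\frac m{r^2}+r|Ju|^2+\partial_rU,\qquad \partial_r^2(r\Omega)=3r|Ju|^2+\partial_r^2(rU).$$

With $\chi=\zeta-rsJu$, the limit forms are

$$E_\infty=v\cdot\chi-rs\,\partial_r\Omega,\qquad Q_\infty=\frac{|\chi|^2}r-s^2\big(\partial_r^2(r\Omega)+2v\cdot Ju\big).$$

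We claim that $Q_\infty$ is positive definite on the kernel of $E_\infty$. If $s=0$, then $Q_\infty=|\zeta|^2/r$. If $s\ne0$ and $E_\infty=0$, then (1) and Lemma 1 give $\nu|\chi|\ge r|s||W'|$. Therefore

$$Q_\infty\ge s^2\Big(\frac{rW'^2}{\nu^2}-(rW)''-2\nu\Big)>0$$

by (2). This proves the claim.

Suppose (5) failed on $Z$ for a sequence $\lambda_j\to\infty$. There would be points of $Z$ and unit vectors $(s_j,\zeta_j)$ with $E_{\lambda_j}=0$ and $Q_{\lambda_j}\le0$. A convergent subsequence would contradict the claim.

Thus (5) holds on $Z$ for all large $\lambda$. Together with Lemmas 3 and 4, this proves fiberwise convexity. The other assertions of Theorem A follow from $\Psi_\lambda^*\Lambda=\Lambda$. ∎

## 5. Proof of Theorem B(1)

### Constants at the Lagrange point

For any $m\in(0,1)$, put $\alpha=m/\ell^3$ and $\beta=M/L^3$. The equation $W'(\ell)=0$ reads $m(\ell^{-2}-\ell)=M(L^{-2}-L)$. Together with $m+M=1$, it gives

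$$\alpha=\frac{1+L+L^2}D,\qquad \beta=\frac{1+\ell+\ell^2}D,\qquad D=1-2\ell L-\ell^2L^2. \tag{8}$$

Since $W'(\frac12)=\frac72-7m$, we have $\ell\le\frac12$ if and only if $m\le\frac12$.

For the rest of this section assume $m\le\frac12$. Then (8) gives

$$\beta\le\alpha,\qquad \alpha+\beta=\frac{4-2\ell L}D\ge4,\qquad \alpha\ge3.$$

The last inequality holds because $1+L+L^2\ge3-3\ell\ge3-6\ell L\ge3D$.

For $0<r<\ell$, put $R=|q-e|$. Since $R>L\ge\ell>r$,

$$\rho:=\frac rR<1,\qquad \kappa:=\frac{M/R^3}{m/r^3}<1,\qquad \frac m{r^3}>3. \tag{9}$$

At $q=re$, the inequality $\kappa\rho<1$ says that $W'''(r)<0$. Hence $W''\ge W''(\ell)=1+2(\alpha+\beta)\ge9$ on $(0,\ell)$. Lemma 2(a) now gives

$$|W'|\ge3\nu. \tag{10}$$

### The first loss of convexity

The fiber over $\infty$ is round, so fix $p\in\mathbb R^n$. Put $\Phi(q)=-H(q,p)$. This function is $m/r+M/R$ plus an affine function of $q$. The fibers over $p$ are its level sets $\{\Phi=C\}$ in $\{0<r<\ell\}$, and they vary smoothly with $C>C_*$.

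For large $C$ they lie in $\{r\le r_0\}$. By Lemma 4 with $\lambda=0$, they then have positive definite second fundamental form.

Suppose that positive definiteness fails for some $C>C_*$, and take the largest such $C$. The domain bounded by this fiber is a limit of convex domains, so it is convex. There are a point $q$ of the fiber and a unit vector $\xi$ with $\Phi_\xi=\Phi_{\xi\xi}=0$ at $q$. By convexity, $\Phi(q+t\xi)\le C$ for small $|t|$. Hence

$$\Phi_\xi=\Phi_{\xi\xi}=\Phi_{\xi\xi\xi}=0,\qquad \Phi_{\xi\xi\xi\xi}\le0. \tag{11}$$

We show that (11) is impossible.

Put $w=(e-q)/R$, $x=u\cdot\xi$ and $y=w\cdot\xi$. Replacing $\xi$ by $-\xi$ if necessary, assume $x\ge0$. For $k\ge2$, the coefficient of $t^k$ in $\Phi(q+t\xi)$ is

$$(-1)^k\frac{mP_k(x)}{r^{k+1}}+\frac{MP_k(y)}{R^{k+1}}.$$

Let

$$\psi(t)=-2P_3(t)=t(3-5t^2),\qquad \gamma(t)=8P_4(t)=35t^4-30t^2+3.$$

The last three conditions in (11) become

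$$1-3x^2=\kappa(3y^2-1), \tag{12}$$

$$\psi(x)=\kappa\rho\,\psi(y), \tag{13}$$

$$\gamma(x)+\kappa\rho^2\gamma(y)\le0. \tag{14}$$

To use the first condition, put $\bar p=J^{T}p$. Then $|\bar p|\le|p|$ and

$$\Phi=\widehat\Omega-\tfrac12|q-\bar p|^2-\tfrac12\big(|p|^2-|\bar p|^2\big).$$

By Lemma 1, $\Phi(q)>C_*$ implies $|q-\bar p|<\nu$. Thus $\Phi_\xi=0$ implies $|\widehat\Omega_\xi|<\nu$.

Using $q-Me=mru-MRw$, we compute

$$\nabla\widehat\Omega=-Au+Bw,\qquad A=m(r^{-2}-r),\quad B=M(R^{-2}-R).$$

Let $B_0=M\big((1-r)^{-2}-(1-r)\big)>0$. Then $A-B_0=|W'|>0$. Moreover $|B|\le B_0$, because $B$ decreases in $R\in[1-r,1+r]$ and $(1-r)^{-2}+(1+r)^{-2}\ge2$. By (10),

$$|Ax-By|<\tfrac13(A-B_0). \tag{15}$$

We now distinguish three cases. By (12), if $x^2<\frac13$ then $y^2>\frac13$, so the cases are exhaustive.

**Case 1: $x^2\ge\frac13$.** By (12), $y^2\le\frac13$. Hence $Ax-By\ge(A-B_0)/\sqrt3$, contradicting (15).

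**Case 2: $x^2<\frac13$ and $\frac13<y^2\le\frac35$.** Put $\sigma=1-3x^2$ and $\tau=3y^2-1$. By (9) and (12), $0<\sigma<\tau\le\frac45$. Define

$$F(t)=(1+t)(4-5t)^2.$$

Then $27\psi(x)^2=F(-\sigma)$ and $27\psi(y)^2=F(\tau)$. We have

$$F(-\sigma)-F(\sigma)=48\sigma-50\sigma^3>0,$$

and $F'(t)=-(4-5t)(6+15t)\le0$ on $[0,\frac45]$. Hence $|\psi(x)|>|\psi(y)|$, contradicting (13).

**Case 3: $x^2<\frac13$ and $y^2>\frac35$.** Since $\psi(x)\ge0$, equation (13) forces $y<0$ and $\psi(x)\le\psi(y)$.

We first show that $x>\frac13$. Suppose $0\le x\le\frac13$. Then $\gamma(x)\ge\gamma(\frac13)=\frac8{81}>0$. So (14) gives $\gamma(y)<0$ and $\gamma(x)\le-\gamma(y)$. Consequently

$$3\psi(x)+\gamma(x)\le3\psi(y)-\gamma(y). \tag{16}$$

The left side is concave on $[0,\frac13]$, since its second derivative is $420x^2-90x-60$. Its endpoint values are $3$ and $\frac{206}{81}$, so it exceeds $\frac52$.

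With $t=-y\ge\sqrt{3/5}$, the right side of (16) is

$$-35t^4+15t^3+30t^2-9t-3.$$

It equals $\frac{12}5$ at $t=\sqrt{3/5}$. Since $20t>15$, its derivative satisfies

$$-20t(7t^2-3)+45t^2-9<36-60t^2\le0.$$

So the right side is at most $\frac{12}5$, contradicting (16).

Thus $\frac13<x<\frac1{\sqrt3}$. By concavity of $\psi$ on $[0,1]$,

$$\psi(x)\ge\min\Big\{\frac{22}{27},\frac4{3\sqrt3}\Big\}>\frac23.$$

Since $\psi(y)\le2$, equation (13) gives $\kappa>\frac13$. By (9), $M/R^3=\kappa m/r^3>1$. Hence $R<1$ and $B>0$. But then $Ax-By>A/3$, contradicting (15).

All three cases are impossible, which proves Theorem B(1). ∎

## 6. Proof of Theorem B(2)

As in Kim's treatment of the Euler problem [6], we examine the critical level near the saddle.

Let $m>\frac12$. Then $\ell>L$, and $\beta>\alpha$ by (8). So the constants

$$\Gamma=\alpha+\beta,\qquad T=\frac\beta L-\frac\alpha\ell$$

are both positive.

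Fix $p=\ell Je$ and put $\Phi(q)=-H(q,p)$. Then $\ell e$ is a critical point of $\Phi$ with value $C_*$. In the plane $q=\ell e+z_1e_1+z_2e_2$, the Legendre expansion gives

$$\Phi=C_*+\Gamma\big(z_1^2-\tfrac12z_2^2\big)+T\big(z_1^3-\tfrac32z_1z_2^2\big)+O(|z|^4).$$

Substitute $z=(st,s)$. The quotient $(\Phi-C_*)/s^2$ is smooth in $(s,t)$ and equals

$$\Gamma\big(t^2-\tfrac12\big)+sT\big(t^3-\tfrac32t\big)+O(s^2).$$

The implicit function theorem at $(s,t)=(0,-1/\sqrt2)$ gives a smooth curve $z=(g(s),s)$ in $\{\Phi=C_*\}$ with

$$g(s)=-\frac s{\sqrt2}+\frac T{2\Gamma}s^2+O(s^3).$$

Fix a small $s>0$, and let $q_0$ be the corresponding point. Then

$$|q_0|<\ell,\qquad g''(s)>0,\qquad \partial_1\Phi(q_0)=-\sqrt2\,\Gamma s+O(s^2)<0.$$

Let $\xi=g'(s)e_1+e_2$. Differentiating $\Phi=C_*$ twice along the curve gives, at $q_0$,

$$\Phi_\xi=0,\qquad \Phi_{\xi\xi}=-g''(s)\,\partial_1\Phi>0.$$

Now put $q_\delta=q_0-\delta e_1$. Since $\partial_1\Phi(q_0)<0$, the values $C=\Phi(q_\delta)$ for small $\delta>0$ fill an interval $(C_*,C_*+\varepsilon)$. By continuity, there is a vector $\xi_\delta$ near $\xi$ with $\Phi_{\xi_\delta}=0$ and $\Phi_{\xi_\delta\xi_\delta}>0$ at $q_\delta$.

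For small $t>0$, both points $q_\delta\pm t\xi_\delta$ satisfy $\Phi>C$ and $|q|<\ell$. They therefore lie in the interior of the domain bounded by the fiber of $\Sigma_C$ over $p$. Their midpoint $q_\delta$ lies on its boundary. Hence this domain is not convex. ∎
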